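\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cL{\mathcal{L}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cR{\mathcal{R}}
\def\cM{\mathcal{M}}
\def\Lip{\operatorname{Lip}}
\def\dist{\operatorname{dist}}

\begin{document}

\title{Calder\'on--Zygmund and Lipschitz Estimates for Periodic Media\\ of General Geometry and Arbitrary Contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study large-scale regularity estimates for periodic elliptic equations and systems of elasticity, with constants that do not depend on the contrast. For scalar equations with symmetric measurable coefficients we prove the Calder\'on--Zygmund estimate for all $1<p<\infty$, with a constant controlled by the number of low-energy modes of a cell. For a composite made of a given number of convex grains per cell, the constant is independent of the shapes, distances and conductivities of the grains. The same estimate holds for elasticity in every multiphase Lipschitz geometry. In such a geometry the Lipschitz estimate is uniform in the contrast if and only if each stiff component is bounded or has a period lattice of full rank. For two phases we find the exact order of the best constant.

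\medskip
\noindent{\it MR (2020) Subject Classification}: 35B27; 74Q05; 42B25.
\end{abstract}

\section{Introduction}

The subject of this paper is the regularity theory, at all scales above the period, for the operator
\begin{equation}\label{op}
\cL(u)=-\operatorname{div}(A\,Du)
\end{equation}
in $\R^d$, $d\ge2$, when $A$ is periodic and has an arbitrarily large ellipticity ratio. Two cases are treated together. In the \emph{scalar case} $u$ is real-valued, $Du=\nabla u$, and $A(x)$ is a symmetric positive definite matrix. In the case of \emph{elasticity} $u$ takes values in $\R^d$, $Du$ is the symmetric part of $\nabla u$, and $A(x)$ is a symmetric positive definite operator on symmetric matrices. We assume that $A$ is measurable and $\Z^d$-periodic. We also assume that $A$ and $A^{-1}$ are bounded, but these bounds will never enter an estimate. Write
$$
Q_r=(-r/2,r/2)^d,\quad Q(x,r)=x+Q_r,\quad Y=Q_1,\quad E(u;\Omega)=\int_\Omega A\,Du\cdot Du\,dx .
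$$
For $1\le R\le\infty$, let $\Lip(R)$ be the smallest constant such that
\begin{equation}\label{Lip}
r^{-d}E(u;Q(x,r))\le \Lip(R)\,s^{-d}E(u;Q(x,s))
\end{equation}
whenever $\cL(u)=0$ in a cube $Q(x,s)$ and $1\le r\le s\le R$. A bound for $\Lip(\infty)$ is the large-scale Lipschitz estimate. We ask for which media this estimate, and the $L^p$ estimate for $\cL(u)=\operatorname{div}F$, are independent of the contrast.

For bounded contrast both estimates go back to M.~Avellaneda and F.~Lin \cite{AL87,AL91}. The theory for unbounded contrast has concentrated on one geometry, that of bounded and well separated inclusions in a connected matrix. Soft inclusions were studied by L.-M.~Yeh \cite{Yeh16} and B.~Russell \cite{Ru17,Ru18}. Z.~Shen \cite{Shen}, whose paper is our starting point, proved the large-scale Lipschitz estimate for elasticity over the whole range from holes to rigid inclusions. For separated inclusions, estimates up to the boundary were later obtained by X.~Fu and W.~Jing \cite{FJ} and by Y.~Liu and Y.~Du \cite{LD}; see also \cite{DG,Wang,Yeh26}. M.~Briane, Y.~Capdeboscq and L.~Nguyen \cite{BCN} proved estimates away from a lattice of thin conducting rods. For general random coefficients, the theory of S.~Armstrong and T.~Kuusi \cite{AK}, sharpened in \cite{AKL}, applies above a length scale that grows with the (coarse-grained) contrast.

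We allow fibers, layers, interpenetrating phases and, in the scalar case, touching inclusions. We work under either of the following conditions, in which $|A|$ is the operator norm.

\begin{itemize}
\item[(S)] (Scalar case.) For some integer $N\ge1$ there is a closed subspace $Z\subset H^1(Q_N)$ of codimension at most $N$ such that
\begin{equation}\label{S}
\int_Y|A|\,v^2\,dx\le N\,E(v;Q_N)\qquad\text{for all }v\in Z .
\end{equation}
\item[(P)] (Scalar case or elasticity.) There are periodic open sets $\emptyset=\Omega_0\subset\Omega_1\subset\dots\subset\Omega_n=\R^d$ with Lipschitz boundaries, and numbers $\kappa\ge1$ and $\mu_1\ge\dots\ge\mu_n>0$, such that
$$
\kappa^{-1}\mu_j|\xi|^2\le A(x)\xi\cdot\xi\le\kappa\mu_j|\xi|^2\qquad\text{for }x\in\Omega_j\setminus\Omega_{j-1}.
$$
\end{itemize}
A constant is called \emph{structural} if it depends only on $d$ and $N$ under (S), and only on $d$, $\kappa$ and the sets $\Omega_j$ under (P). In particular it does not depend on the $\mu_j$.

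Condition (P) makes no assumption of connectedness. Condition (S) involves no geometry at all. It bounds the number of small eigenvalues of a weighted Neumann problem on a cell, a quantity familiar from numerical methods for high-contrast problems \cite{EGLW}. For the main example, suppose that $\kappa^{-1}aI\le A\le\kappa aI$, where
\begin{equation}\label{grains}
a=\sum_{i=1}^m\mu_i\sum_{z\in\Z^d}\chi_{F_i+z},\qquad \mu_i>0,
\end{equation}
and $F_1,\dots,F_m\subset Q_2$ are convex open sets whose translates cover $\R^d$ up to a null set. Let $Z$ consist of the functions with mean zero on each translate $F_i+z$ that meets $Y$. The Poincar\'e constant of a convex domain is bounded in terms of its diameter \cite{PW}. Hence (S) holds with $N=N(d,m,\kappa)$. The grains may be arbitrarily thin, and they may overlap, touch or nearly touch.

Our principal result is the following.

\begin{thm}\label{main1}
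Assume (S) or (P), and let $1<p<\infty$. Suppose that $\cL(u)=\operatorname{div}F$ in $\R^d$, where $F$ and $Du$ belong to $L^2(\R^d)$, and $F$ is symmetric in the case of elasticity. Then
\begin{equation}\label{CZ}
\sum_{z\in\Z^d}\Big(\int_{z+Y}A\,Du\cdot Du\Big)^{p/2}\le C_p\sum_{z\in\Z^d}\Big(\int_{z+Y}A^{-1}F\cdot F\Big)^{p/2},
\end{equation}
where $C_p$ is a structural constant that also depends on $p$.
\end{thm}

After rescaling, \eqref{CZ} is the $W^{1,p}$ estimate for the coefficients $A(x/\varepsilon)$ down to the scale $\varepsilon$. For the media \eqref{grains} it is uniform in $\varepsilon$ and in the shapes, positions and conductivities of the grains. The dependence on $N$ cannot be dropped; see Remark \ref{re-N}.

At the endpoint $p=\infty$ the answer depends on the topology of the medium. The \emph{rank} of a connected component $G$ of $\Omega_j$ is the rank of its period lattice $\{z\in\Z^d:G+z=G\}$. Bounded components have rank $0$, fibers have rank $1$, and layers have rank $d-1$. We call the index $j$ \emph{degenerate} if $\Omega_j$ has a component of rank strictly between $0$ and $d$.

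\begin{thm}\label{main2}
Assume (P). Let $k$ be the smallest positive rank of a component of one of the sets $\Omega_j$, and let $\gamma\ge1$ be the product of the ratios $\mu_j/\mu_{j+1}$ over the degenerate indices. If $\cL(u)=0$ in $Q(x,R)$ and $1\le r\le R$, then
\begin{equation}\label{upper}
r^{-d}E(u;Q(x,r))\le C\min\big(R/r,\sqrt\gamma\,\big)^{d-k}\,R^{-d}E(u;Q(x,R)).
\end{equation}
Conversely, if $\Omega_j$ has a component of rank $\ell$ with $0<\ell<d$, then
\begin{equation}\label{lower}
\Lip(R)\ge c\min\Big(R,\sqrt{\mu_j/\mu_{j+1}}\Big)^{d-\ell}.
\end{equation}
The constants $C,c>0$ are structural. In particular, $\Lip(\infty)$ is bounded independently of $\mu_1,\dots,\mu_n$ if and only if every component of every $\Omega_j$ has rank $0$ or $d$.
\end{thm}

For two phases the bounds match, and in every Lipschitz geometry
$$
\Lip(R)\approx\min\Big(R,\sqrt{\mu_1/\mu_2}\Big)^{d-k}.
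$$
In the setting of \cite{Shen}, $\Omega_1$ is the matrix or the union of the inclusions, so $k=d$ and we recover the energy form of the estimate proved there. We also have $k=d$ when both phases are connected, and when the stiff phase consists of several disjoint $d$-dimensional networks. On the other hand, for three disjoint orthogonal families of stiff fibers in $\R^3$ we get $\Lip(\infty)\approx\mu_1/\mu_2$, even if the homogenized conductivity is isotropic.

Under (S) there are no phases to look at. The Lipschitz estimate is then decided by a test at a single scale.

\begin{thm}\label{main3}
Assume (S) or (P). There are structural constants $C,c>0$ such that $\Lip(R)\le CR^{d-1}$ for all $R\ge1$. If $\Lip(R_0)<cR_0$ for one $R_0<\infty$, then $\Lip(\infty)\le CR_0^C$.
\end{thm}

The proof also covers cubic arrays of touching or nearly touching conducting balls, and the planar checkerboard.

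\begin{cor}\label{cor}
Let $F\subset Y$ be a convex open set that is invariant under the symmetries of $Y$. Let $a=\mu\ge1$ on $F+\Z^d$ and $a=1$ elsewhere. In the scalar case, if $\kappa^{-1}aI\le A\le\kappa aI$, then $\Lip(\infty)\le C(d,\kappa)$.
\end{cor}

Let us outline the argument. In homogenization, $W^{1,p}$ estimates are usually derived from Lipschitz estimates or from comparison with a uniformly elliptic homogenized operator \cite{AL91,CP}. By Theorem \ref{main2} these are not available here. We first reduce the medium to a periodic network of bounded combinatorial complexity. Network approximations are classical for particular geometries \cite{Koz,BP,BK}. To obtain one from (S) alone we adapt the step function approximation of T.~C.~Kwok, L.~C.~Lau, Y.~T.~Lee, S.~Oveis Gharan and L.~Trevisan \cite{KLLOT}.

Next we use the fact that lattice differences of solutions are solutions, as S.~Armstrong, T.~Kuusi and C.~Smart \cite{AKS} and Shen \cite{Shen} did. A single difference does not satisfy a uniform Caccioppoli inequality, because it may compare values on two unrelated stiff components. The key step, Theorem \ref{Cacc}, shows that a product of differences taken along \emph{all} period lattices of the network does, on a convex body of any eccentricity. For elasticity this requires a cut-off procedure that respects the bending and twisting of thin components. Applied on balls, the inequality gives \eqref{upper}. Applied on parallelepipeds, it gives off-diagonal bounds for each piece of a multiparameter Littlewood--Paley decomposition, and these yield Theorem \ref{main1}. We do not address boundary estimates, or elasticity with non-Lipschitz contacts.

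Section \ref{s2} contains the reduction to a network, and Section \ref{s3} the Caccioppoli inequality. Upper and lower bounds for $\Lip(R)$ are proved in Sections \ref{s4} and \ref{s5}. Theorem \ref{main1} is proved in Section \ref{s6}.

Throughout, $C$ and $c$ are positive structural constants and $B_r$ is the closed ball of radius $r$ centered at $0$. We set $\tau_zu=u(\cdot+z)$ and $\Delta_z=\tau_z-1$ for $z\in\Z^d$. The kernel of $D$, which consists of constants or of rigid displacements, is denoted by $\cR$. By Korn's inequality on a bounded Lipschitz domain $U$ we mean $\inf_{\chi\in\cR}\|v-\chi\|_{H^1(U)}\le C_U\|Dv\|_{L^2(U)}$; see \cite{OSY}. In the scalar case this is Poincar\'e's inequality.

\section{Preliminaries on periodic networks}\label{s2}

Let $\mathcal I$ be a finite set. A \emph{vertex} is a pair $\alpha=(i,z)\in\mathcal I\times\Z^d$. We put $x_\alpha=z$ and $\alpha+y=(i,z+y)$. A \emph{network} consists of weights $\sigma_1\ge\dots\ge\sigma_n>0$ and translation invariant graphs $\Gamma_1\subset\dots\subset\Gamma_n$ on these vertices, with edges of bounded length, such that $\Gamma_n$ is connected.

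A connected component $G$ of $\Gamma_j$ is a \emph{cluster of level $j$}. Its lattice is $\Lambda_G=\{y\in\Z^d:G+y=G\}$, and its rank is the dimension of $V_G=\operatorname{span}\Lambda_G$. If $\alpha$ and $\alpha+y$ both lie in $G$, then $y\in\Lambda_G$. Thus $G$ is a finite union of $\Lambda_G$-orbits, and it stays within a bounded distance of a translate of $V_G$. Also $G\subset G'$ implies $\Lambda_G\subset\Lambda_{G'}$. Up to translation there are finitely many clusters. We denote by $\cF$ the finite family of nonzero lattices of clusters of all levels, and fix a basis of each. Note that $\Z^d\in\cF$. A level is \emph{degenerate} if it has a cluster of rank strictly between $0$ and $d$.

A \emph{configuration} is a family $\psi=(\psi_\alpha)$ with $\psi_\alpha\in\cR$. Translations act by $(\tau_y\psi)_\alpha=\tau_y(\psi_{\alpha+y})$. For $\chi\in\cR$ let $|\chi|_\alpha=\|\chi\|_{L^2(x_\alpha+Y)}$, and define
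$$
\cE_j(\psi;\Omega)=\sum_{\alpha:\,x_\alpha\in\Omega}\ \sum_{\beta:\,\alpha\beta\in\Gamma_j}|\psi_\beta-\psi_\alpha|_\alpha^2,\qquad \cE=\sum_{j=1}^n\sigma_j\cE_j .
$$

\begin{lemma}\label{steps}
Assume (S). There is a partition of $Y$ into at most $N^N$ sets $Y_i$ of positive measure such that
\begin{equation}\label{part}
\sum_i\inf_{t\in\R}\int_{Y_i}|A|\,|v-t|^2\le CE(v;Q_N)\qquad\text{for all }v\in H^1(Q_N).
\end{equation}
\end{lemma}

\begin{proof}
We begin with a single $f$ satisfying $E(f;Q_N)=1$ and argue as in \cite{KLLOT}. For an interval $(s,t)\ne\R$ let
$$
f_{s,t}=\dist\big(f,\R\setminus(s,t)\big),\qquad m(s,t)=\int_Y|A|f_{s,t}^2 .
$$
The function $m(s,\cdot)$ is continuous and nondecreasing. Let $s_0=-\infty$ and choose $s_1$ with $m(s_0,s_1)=2N$. As long as $m(s_i,\infty)>2N$, choose $s_{i+1}$ with $m(s_i,s_{i+1})=2N$. The functions $f_{s_i,s_{i+1}}$ are orthogonal for both quadratic forms in \eqref{S}, and each has energy at most $1$. So every nonzero linear combination of them violates \eqref{S}, and there are at most $N$ of them. We obtain at most $N$ numbers $s_1,s_2,\dots$ with
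$$
\int_Y|A|\min_{i\ge1}|f-s_i|^2\le2N(N+1).
$$
Partition $Y$ according to which $s_i$ is nearest to $f(x)$.

Now give $H^1(Q_N)/\R$ the Hilbert norm $E(\cdot\,;Q_N)^{1/2}$. The image of $Z$ is closed, and its orthogonal complement has an orthonormal basis $(f_l)$ with at most $N$ elements. Take the common refinement of the partitions associated with the $f_l$, ignoring null sets. Any $v$ equals a constant plus $v_0+\sum t_lf_l$, where $v_0\in Z$ and $E(v_0;Q_N)+\sum t_l^2=E(v;Q_N)$. Approximating $v_0$ by $0$ and each $f_l$ by its step function gives \eqref{part}.
\end{proof}

\begin{thm}\label{net}
Assume (S) or (P). There are a network, a linear map $J$ from $H^1_{\rm loc}(\R^d)$ to configurations, and a linear map $H$ in the opposite direction, with the following properties. Both maps commute with translations. The value $(Jv)_\alpha$ depends only on $v$ in $Q(x_\alpha,C)$, and $H\psi$ on $z+Y$ depends only on the $\psi_\alpha$ with $x_\alpha\in Q(z,C)$. For $z\in\Z^d$,
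\begin{align}
\cE(Jv;\{z\})+\int_{z+Y}|A|\,|v-HJv|^2&\le CE(v;Q(z,C)),\label{n1}\\
E(H\psi;z+Y)&\le C\cE(\psi;Q(z,C)).\label{n2}
\end{align}
If $\alpha$ is an endpoint of an edge of $\Gamma_j$, then
\begin{equation}\label{n3}
\sigma_j\,|(JH\psi)_\alpha-\psi_\alpha|_\alpha^2\le C\cE(\psi;Q(x_\alpha,C)).
\end{equation}
Under (S), the family $(\Gamma_j)$ belongs to a finite list determined by $d$ and $N$. Under (P), it is determined by the sets $\Omega_j$, we have $\sigma_j=\mu_j$, and the clusters of level $j$ have the same nonzero lattices as the components of $\Omega_j$.
\end{thm}

Consequently, any quantity determined by the graphs alone is bounded by a structural constant.

\begin{proof}
{\bf Case I: condition (S).} For $\alpha=(i,z)$ let $Y_\alpha=Y_i+z$, with $Y_i$ as in Lemma \ref{steps}. We identify $\psi$ with the function equal to $\psi_\alpha$ on $Y_\alpha$. Let $(Jv)_\alpha$ be the mean of $v$ on $Y_\alpha$ with respect to $|A|\,dx$. Define
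\begin{equation}\label{q}
q_z(\psi)=\min_{f\in H^1(Q(z,3))}\int_{Q(z,3)}\big(A\nabla f\cdot\nabla f+|A|\,|f-\psi|^2\big).
\end{equation}
The minimizer $f_z$ is linear in $\psi$. The quadratic form $q_z$ involves the $\psi_\alpha$ with $x_\alpha\in Q(z,3)$, and it vanishes exactly when these are all equal. Using $|f_z|$ as a competitor we see that $q_z(|\psi|)\le q_z(\psi)$. With $\psi=\chi_{Y_\alpha}-\chi_{Y_\beta}$, this shows that the off-diagonal entries of $q_z$ are nonpositive. Its row sums are zero, so
$$
q_z(\psi)=\sum_{\{\alpha,\beta\}}c^z_{\alpha\beta}(\psi_\alpha-\psi_\beta)^2,\qquad c^z_{\alpha\beta}\ge0 .
$$
Let $c_{\alpha\beta}=\sum_zc^z_{\alpha\beta}$, let $\sigma_1>\dots>\sigma_n$ be its distinct positive values, and let $\Gamma_j$ consist of the pairs with $c_{\alpha\beta}\ge\sigma_j$. Every edge satisfies $|x_\alpha-x_\beta|_\infty\le2$, which leaves finitely many possibilities for $(\Gamma_j)$. The description of the kernel of $q_z$ shows that $\Gamma_n$ is connected. The total weight of $\alpha\beta$ in $\cE$ lies between $c_{\alpha\beta}$ and $nc_{\alpha\beta}$.

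Put $H\psi=\sum_z\eta_zf_z$, where $\eta_z=\eta(\cdot-z)$ is a partition of unity with $\eta\in C_0^\infty(Q_3)$. Then
$$
H\psi-\psi=\sum_z\eta_z(f_z-\psi),\qquad \nabla H\psi=\sum_z\eta_z\nabla f_z+\sum_z(f_z-\psi)\nabla\eta_z ,
$$
and therefore
\begin{equation}\label{n4}
E(H\psi;z+Y)+\int_{z+Y}|A|\,|H\psi-\psi|^2\le C\sum_{|y-z|_\infty\le1}q_y(\psi).
\end{equation}
This gives \eqref{n2}. Taking $f=v$ in \eqref{q} and using \eqref{part}, we get $q_z(Jv)\le CE(v;Q(z,C))$. Together with \eqref{part} and \eqref{n4}, this gives \eqref{n1}. Finally, the competitor $f=0$ shows that $c_{\alpha\beta}\le\sum_zq_z(\chi_{Y_\alpha})\le3^d\int_{Y_\alpha}|A|$. Hence \eqref{n3} follows from \eqref{n4} and Jensen's inequality.

\medskip\noindent
{\bf Case II: condition (P).} Here $A$ is comparable to $\sum_j\mu_j\chi_{\Omega_j}$. Cover $\R^d$ by a periodic, locally finite family of open balls $U_\alpha$ with centers in $x_\alpha+\overline Y$. We take them so small that each nonempty $U_\alpha\cap\Omega_j$ lies in a connected Lipschitz domain $U_{\alpha,j}\subset\Omega_j$ of diameter at most $1$. Let $(\eta_\alpha)$ be a smooth partition of unity subordinate to this cover. All choices are made periodically. Join $\alpha\neq\beta$ in $\Gamma_j$ if $U_\alpha\cap U_\beta\cap\Omega_j\ne\emptyset$, and let $\sigma_j=\mu_j$. Each ball meets at most one component of $\Omega_j$. The balls that meet a given component form one cluster, and the remaining vertices are isolated. This proves the assertion about lattices.

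Let $H\psi=\sum\eta_\alpha\psi_\alpha$. Let $(Jv)_\alpha$ be the orthogonal projection of $v$ onto $\cR$ in $L^2(U_\alpha\cap\Omega_{j(\alpha)})$, where $j(\alpha)$ is the first index for which this intersection is nonempty. By Korn's inequality on $U_{\alpha,j}$ and the equivalence of norms on $\cR$,
$$
\|v-(Jv)_\alpha\|_{L^2(U_\alpha\cap\Omega_j)}\le C\|Dv\|_{L^2(U_{\alpha,j})}\qquad(j\ge j(\alpha)).
$$
This bounds $v-HJv=\sum\eta_\alpha(v-(Jv)_\alpha)$ on $\Omega_j$, and also $(Jv)_\alpha-(Jv)_\beta$ for $\alpha\beta\in\Gamma_j$. Squaring, multiplying by $\mu_j$ and summing over $j$ gives \eqref{n1}. On $U_\alpha\cap\Omega_j$ we have $H\psi-\psi_\alpha=\sum_{\alpha\beta\in\Gamma_j}\eta_\beta(\psi_\beta-\psi_\alpha)$. Hence
$$
\|H\psi-\psi_\alpha\|^2_{H^1(U_\alpha\cap\Omega_j)}\le C\cE_j(\psi;\{x_\alpha\}),
$$
which gives \eqref{n2} and \eqref{n3}.
\end{proof}

The next lemma moves the vertices so that every cluster becomes flat.

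\begin{lemma}\label{flat}
There are points $\theta_\alpha\in\R^d$ such that $\theta_{\alpha+y}=\theta_\alpha+y$, $|\theta_\alpha-x_\alpha|\le C$, and $\theta_\beta-\theta_\alpha\in V_G$ whenever $\alpha$ and $\beta$ lie in the same cluster $G$.
\end{lemma}

\begin{proof}
Choose points $x_G\in\R^d$ with $x_{G+y}-x_G-y\in V_G$, starting from one cluster in each translation class. Given $\alpha$, let $G_j$ be its cluster of level $j$ and $P_j$ the orthogonal projection onto $V_{G_j}$. These projections increase to $P_n=I$. Put
$$
\theta_\alpha=x_\alpha-\sum_{j=1}^{n-1}(P_{j+1}-P_j)(x_\alpha-x_{G_j}).
$$
Since $P_{j+1}-P_j$ vanishes on $V_{G_j}$, we have $\theta_{\alpha+y}=\theta_\alpha+y$, and so $\theta_\alpha-x_\alpha$ is bounded. Moreover $(I-P_l)\theta_\alpha=\sum_{j\ge l}(P_{j+1}-P_j)x_{G_j}$ depends only on $G_l$.
\end{proof}

\section{A Caccioppoli inequality for products of differences}\label{s3}

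Let $K$ be a compact convex set with $K=-K$ and $B_1\subset K$. For $\Lambda\in\cF$, let $h_\Lambda\ge1$ be the largest $h$ such that $B_h\cap\operatorname{span}\Lambda\subset K$. Observe that $\Lambda\subset\Lambda'$ implies $h_\Lambda\ge h_{\Lambda'}$. We say that $T$ is \emph{adapted to $K$} if
\begin{equation}\label{T}
T=\prod_{\Lambda\in\cF}\Delta_{z_\Lambda}\Delta_{z'_\Lambda},\qquad z_\Lambda,z'_\Lambda\in\Lambda\cap B_{h_\Lambda}.
\end{equation}

\begin{thm}\label{Cacc}
There is a structural constant $C$, independent of $K$, with the following property. If $T$ is adapted to $K$, $\rho\ge1$, and $\cL(u)=0$ in $C\rho K$, then
\begin{equation}\label{C}
E(Tu;\rho K)\le\frac C\rho\,E(u;C\rho K).
\end{equation}
\end{thm}

We may extend $u$ to a function in $H^1_{\rm loc}(\R^d)$. The equation is used only at the end of the proof. Write
$$
(Ju)_\alpha(x)=t^0_\alpha+W^0_\alpha(x-\theta_\alpha),
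$$
where $W^0_\alpha$ is skew-symmetric, and $W^0=0$ in the scalar case. Translations act on $t^0$ and $W^0$ by shifting the index. Thus $\psi=JTu$ has the coefficients $t=Tt^0$ and $W=TW^0$.

The following notation refers to a fixed level $l$. Let $f$ be a quantity attached to a vertex or an edge within distance $C$ of the origin, and let $f(y)$ be the same quantity at the translate by $y$. We write $f=O(s)$ if, for every $m\ge1$,
$$
\sum_{y\in\Z^d\cap m\rho K}|f(y)|^2\le C_m\,s^2\,\cE_l(Ju;C_m\rho K).
$$
Such bounds can be added, can be multiplied by bounded factors, and are preserved by $\tau_z$ for $z\in CK$. For an edge $\alpha\beta\in\Gamma_l$, the definition of $\cE_l$ gives
\begin{equation}\label{edge}
W^0_\beta-W^0_\alpha=O(1),\qquad t^0_\beta-t^0_\alpha-W^0_\alpha(\theta_\beta-\theta_\alpha)=O(1).
\end{equation}
If $b$ is a basis vector of the lattice of a cluster of level at most $l$ that contains $\alpha$, then $\alpha$ and $\alpha+b$ are joined in $\Gamma_l$ by a path of bounded length. Hence
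\begin{equation}\label{step}
\Delta_bW^0_\alpha=O(1),\qquad \Delta_bt^0_\alpha-W^0_\alpha b=O(1).
\end{equation}
Finally, if $z\in\Lambda\cap B_{h_\Lambda}$, then by telescoping
\begin{equation}\label{tel}
\Delta_z=\sum_bS_{z,b}\Delta_b .
\end{equation}
Here $b$ runs over the basis of $\Lambda$, and $S_{z,b}$ is a sum of at most $Ch_\Lambda$ terms $\pm\tau_y$ with $y\in\Lambda\cap CK$.

\begin{lemma}\label{Korn}
Let $\Lambda\ne\{0\}$ be the lattice of the cluster of level $l$ containing $\alpha$. Let $P$ be the orthogonal projection onto $V=\operatorname{span}\Lambda$, and let $h=h_\Lambda$ and $z,z'\in\Lambda\cap B_h$. In the scalar case $\Delta_zt^0_\alpha=O(h)$. For elasticity,
\begin{equation}\label{K}
\Delta_zW^0_\alpha=O(h),\qquad \Delta_z\Delta_{z'}t^0_\alpha=O(h^2),\qquad P\Delta_z\Delta_{z'}t^0_\alpha=O(h).
\end{equation}
\end{lemma}

\begin{proof}
The scalar statement and the first bound in \eqref{K} follow from \eqref{step} and \eqref{tel}. Since $\Delta_b\Delta_{z'}t^0_\alpha=(\Delta_{z'}W^0_\alpha)b+O(1)$, so does the second. The same identity gives the third, once we know that
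\begin{equation}\label{K1}
\Delta_{z'}PW^0_\alpha P=O(1).
\end{equation}
Fix $y_0\in\Z^d$ and let $e(y)=\cE_l(Ju;Q(y_0+y,C))$. Let $f:V\to V$ interpolate the values $Pt^0_{\alpha+y_0+y}$, $y\in\Lambda$, multilinearly on each cell of $\Lambda$. The paths used for \eqref{step} show that, on the cell with corner $y$, the gradient of $f$ differs from the skew-symmetric map $PW^0_{\alpha+y_0+y}P$ by at most $Ce(y)^{1/2}$. Korn's inequality for gradients on a ball of $V$ is scale invariant. It provides a constant matrix $\overline W$ with
$$
\sum_{y\in\Lambda\cap B_{2h}}|PW^0_{\alpha+y_0+y}P-\overline W|^2\le C\sum_{y\in\Lambda\cap B_{Ch}}e(y).
$$
Therefore $\sum_{y\in\Lambda\cap B_h}|\Delta_{z'}PW^0_{\alpha+y_0+y}P|^2$ obeys the same bound. We sum over $y_0\in(m+1)\rho K$ and divide by the number of points in $\Lambda\cap B_h$ to obtain \eqref{K1}.
\end{proof}

By John's theorem $K$ is comparable to an ellipsoid. So there is a smooth $\varphi$, supported in $C\rho K$, with $0\le\varphi\le1$, $\varphi=1$ on $\rho K$, and
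\begin{equation}\label{phi}
|P_\Lambda\nabla\varphi|\le\frac C{\rho h_\Lambda},\qquad |P_\Lambda\nabla^2\varphi\,P_{\Lambda'}|\le\frac C{\rho^2h_\Lambda h_{\Lambda'}}\qquad(\Lambda,\Lambda'\in\cF),
\end{equation}
where $P_\Lambda$ is the orthogonal projection onto $\operatorname{span}\Lambda$. In particular $|\nabla\varphi|\le C/\rho$.

\begin{lemma}\label{cut}
There is a configuration $\widetilde\psi$, vanishing for $x_\alpha\notin C\rho K$, such that for every level $l$,
\begin{equation}\label{cut0}
\sum_{z\in\Z^d}\cE_l\big(\widetilde\psi-\varphi(z)\psi;Q(z,C)\big)\le\frac C{\rho^2}\,\cE_l(Ju;C\rho K).
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi_\alpha=\varphi(\theta_\alpha)$. We take
$$
\widetilde\psi_\alpha(x)=\varphi_\alpha\psi_\alpha(x)+X_\alpha(x-\theta_\alpha),
$$
where $X_\alpha$ is skew-symmetric and vanishes if $\nabla\varphi(\theta_\alpha)=0$. Fix $l$ and an edge $\alpha\beta\in\Gamma_l$, and put $\zeta=\theta_\beta-\theta_\alpha$. In the contribution of this edge to \eqref{cut0} we may replace $\varphi(z)$ by $\varphi_\alpha$, because $|\varphi(z)-\varphi_\alpha|\le C/\rho$ and $|\psi_\beta-\psi_\alpha|_\alpha=O(1)$. We then compute the gradient of $(\widetilde\psi_\beta-\varphi_\alpha\psi_\beta)-(\widetilde\psi_\alpha-\varphi_\alpha\psi_\alpha)$ and its value at $\theta_\beta$. As there are finitely many edges up to translation, it suffices to prove
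\begin{align}
(\varphi_\beta-\varphi_\alpha)W_\beta+X_\beta-X_\alpha&=O(1/\rho),\label{c1}\\
(\varphi_\beta-\varphi_\alpha)t_\beta-X_\alpha\zeta&=O(1/\rho).\label{c2}
\end{align}

Let $\Lambda_1\subset\dots\subset\Lambda_n$ be the lattices of the clusters containing $\alpha$. Write $P_j$ for the projections onto their spans, $P_0=0$, $P_j^\perp=I-P_j$, and $h_j=h_{\Lambda_j}$. For $j\ge l$ these objects are the same for $\beta$. By Lemma \ref{flat}, $\zeta=P_l\zeta$. Thus $\zeta=0$ if $\Lambda_l=\{0\}$, and otherwise $|\varphi_\beta-\varphi_\alpha|\le C/(\rho h_l)$. In the scalar case we take $X=0$, and Lemma \ref{Korn} finishes the proof.

For elasticity and $\Lambda\in\cF$, write $T=\Delta_{z_\Lambda}T_\Lambda$. By \eqref{tel}, $t=\sum_bS_{z_\Lambda,b}T_\Lambda\Delta_bt^0$. Guided by \eqref{step}, we define at every vertex a substitute for $t$,
$$
s^\Lambda=\sum_b\big(S_{z_\Lambda,b}T_\Lambda W^0\big)b .
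$$
By \eqref{step}, \eqref{edge} and Lemma \ref{Korn}, respectively,
\begin{align}
s^{\Lambda_j}_\alpha-t_\alpha&=O(h_j)&&\text{if }j\le l\text{ and }\Lambda_j\ne\{0\},\label{s1}\\
s^\Lambda_\beta-s^\Lambda_\alpha&=O(h_\Lambda)&&\text{for all }\Lambda\in\cF,\label{s2e}\\
s^\Lambda_\alpha&=O(h_\Lambda h_l)&&\text{for all }\Lambda\in\cF,\text{ if }\Lambda_l\ne\{0\}.\label{s3e}
\end{align}
For \eqref{s3e} we used that $T_\Lambda$ still contains a difference along $\Lambda_l$. Let $p\wedge q$ denote the skew-symmetric map $x\mapsto(q\cdot x)p-(p\cdot x)q$. We define
$$
X_\alpha=\sum_{j:\,\Lambda_j\ne\{0\}}\big(P_j^\perp s_\alpha^{\Lambda_j}\big)\wedge g_j(\alpha),\qquad g_j(\alpha)=(P_j-P_{j-1})\nabla\varphi(\theta_\alpha).
$$
This definition depends only on $\alpha$, and $|g_j|\le C/(\rho h_j)$. Split $X=X^-+X^+$, where $X^-$ contains the terms with $j\le l$.

Consider first $j>l$. Both $P_j^\perp s^{\Lambda_j}_\alpha$ and $g_j(\alpha)$ are orthogonal to $\zeta$. By \eqref{phi}, $|g_j(\beta)-g_j(\alpha)|\le C/(\rho^2h_jh_l)$, and this difference is zero if $\Lambda_l=\{0\}$. Using \eqref{s2e} and \eqref{s3e} we obtain
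\begin{equation}\label{Xplus}
X^+_\alpha\zeta=0,\qquad X^+_\beta-X^+_\alpha=O(1/\rho).
\end{equation}
If $\Lambda_l=\{0\}$, then $X^-=0$ at both endpoints and $\varphi_\beta=\varphi_\alpha$, so \eqref{c1} and \eqref{c2} follow.

Suppose that $\Lambda_l\ne\{0\}$, and write $P=P_l$ and $h=h_l$. By Lemma \ref{Korn} and \eqref{edge},
\begin{equation}\label{sizes}
W=O(h),\quad t=O(h^2),\quad Pt=O(h)\quad\text{at }\alpha\text{ and }\beta,\qquad t_\beta-t_\alpha=O(h).
\end{equation}
For $j\le l$ with $\Lambda_j\neq\{0\}$ we have $h\le h_j$, so \eqref{s1} and \eqref{sizes} give
$$
P_j^\perp s^{\Lambda_j}_\alpha-P^\perp t_\alpha=P_j^\perp\big(s^{\Lambda_j}_\alpha-t_\alpha\big)+(P-P_j)t_\alpha=O(h_j).
$$
Since $\sum_{j\le l}g_j(\alpha)=P\nabla\varphi(\theta_\alpha)$, it follows that
\begin{equation}\label{Xminus}
X^-_\alpha=(P^\perp t_\alpha)\wedge P\nabla\varphi(\theta_\alpha)+O(1/\rho).
\end{equation}
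The same argument, with the lattices of $\beta$, gives \eqref{Xminus} at $\beta$. By \eqref{phi}, $|P\nabla\varphi|\le C/(\rho h)$ and $|P\nabla\varphi(\theta_\beta)-P\nabla\varphi(\theta_\alpha)|\le C/(\rho h)^2$. Hence \eqref{sizes} yields $X^-_\beta-X^-_\alpha=O(1/\rho)$ and $(\varphi_\beta-\varphi_\alpha)W_\beta=O(1/\rho)$. With \eqref{Xplus}, this proves \eqref{c1}.

For \eqref{c2}, let $\delta=\nabla\varphi(\theta_\alpha)\cdot\zeta$. Then $|\delta|\le C/(\rho h)$ and $|\varphi_\beta-\varphi_\alpha-\delta|\le C/(\rho h)^2$. By \eqref{Xplus}--\eqref{Xminus},
$$
(\varphi_\beta-\varphi_\alpha)t_\beta=\delta t_\alpha+O(1/\rho),\qquad X_\alpha\zeta=\delta P^\perp t_\alpha+O(1/\rho).
$$
The difference is $\delta Pt_\alpha+O(1/\rho)=O(1/\rho)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{Cacc}]
Let $v=Tu$, so that $\psi=Jv$, and let
$$
w=\varphi(v-H\psi)+H\widetilde\psi .
$$
This function is supported in $C\rho K$. On each cell $z+Y$, the error $e=Dw-\varphi Dv$ equals
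$$
\nabla\varphi\odot(v-H\psi)+DH\big(\widetilde\psi-\varphi(z)\psi\big)+(\varphi(z)-\varphi)DH\psi ,
$$
where $\odot$ is the symmetrized tensor product, or the ordinary product in the scalar case. The operator $T$ is a sum of boundedly many terms $\pm\tau_y$ with $y\in CK$. So the energy of $v$ on a fixed multiple of $\rho K$ is at most $CE(u;C\rho K)$. By \eqref{n1}, \eqref{n2} and Lemma \ref{cut},
\begin{equation}\label{err}
\int Ae\cdot e\le C\rho^{-2}E(u;C\rho K).
\end{equation}
If the constant in the hypothesis is large enough, then by periodicity $\cL(v)=0$ near the support of $w$. Testing with $w$, we get
$$
E(v;\rho K)\le\int\varphi\,A\,Dv\cdot Dv=-\int A\,Dv\cdot e\le C\rho^{-1}E(u;C\rho K).\qedhere
$$
\end{proof}

\begin{remark}\label{delete}
Let $\gamma$ be the product of $\sigma_j/\sigma_{j+1}$ over the degenerate levels. Deleting these levels leaves a network whose family $\cF'$ consists of lattices of rank $d$, and whose energy $\cE'$ satisfies $\cE'\le\cE\le n\gamma\cE'$. For this network \eqref{n1} is unchanged and \eqref{n2} holds with the constant $C\gamma$. The proof above therefore applies, with an extra factor $\gamma$ in \eqref{err}. We conclude that if the product in \eqref{T} is taken over $\cF'$ only, then \eqref{C} holds with $C\sqrt\gamma/\rho$ in place of $C/\rho$.
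\end{remark}

\section{Large-scale Lipschitz estimates}\label{s4}

\begin{thm}\label{up}
Assume (S) or (P). Let $k$ be the smallest rank of a lattice in $\cF$, and let $\gamma$ be as in Remark \ref{delete}. Then \eqref{upper} holds.
\end{thm}

\begin{proof}
Write $\|u\|_t=E(u;B_t)^{1/2}$ and $\Theta=\min(R/r,\sqrt\gamma)^{(d-k)/2}$. After an integer translation and a change of constants, it suffices to show that
\begin{equation}\label{u0}
\|u\|_r\le C\Theta\,(r/R)^{d/2}\|u\|_R
\end{equation}
when $\cL(u)=0$ in $B_R$ and $1\le r\le R/C_1$, where $C_1$ is a large structural constant.

Let $M_\Lambda^h$ be the average of $\tau_z$ over $z\in\Lambda\cap B_h$. For $h\ge1$ put $s=h/\sqrt\gamma$ and
$$
T'=\prod_{\Lambda\in\cF}(1-M_\Lambda^h)^2,\qquad T''=\prod_{\Lambda\in\cF'}(1-M_\Lambda^s)^2,\qquad T_h=(T'+T''-T'T'')^{2d}.
$$
We say that $S=\sum c_z\tau_z$ has size $h$ if $\sum|c_z|\le C$ and $c_z=0$ for $|z|>Ch$. In that case $\|Sf\|_t\le C\|f\|_{t+Ch}$. All the operators just defined have size $h$.

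The operator $T'$ is an average of operators adapted to $B_h$. If $s\ge1$, then $T''$ is an average of operators to which Remark \ref{delete} applies with $K=B_s$. If $s<1$, then $T''=0$. It follows that $\|T'u\|_t+\|T''u\|_t\le C(h/t)^{1/2}\|u\|_{Ct}$ for $t\ge h$ and any solution $u$ in $B_{Ct}$. By iteration,
\begin{equation}\label{u1}
\|T_hu\|_t\le C(h/t)^d\|u\|_{Ct}\qquad\text{for }h\le t\le R/C.
\end{equation}

Next we claim that for any function $f$,
\begin{equation}\label{u2}
\|(1-T_h)f\|_r\le C\Theta\,(r/h)^{d/2}\|f\|_{Ch}\qquad\text{for }r\le h\le R.
\end{equation}
The operator $1-T_h$ is the product of $(1-T')(1-T'')$ and an operator of size $h$. Hence it is a sum of boundedly many terms $M_\Lambda^hM_{\Lambda'}^sS$, where $\Lambda\in\cF$, $\Lambda'\in\cF'$ and $S$ has size $h$. Let $z$ and $z'$ be independent and uniformly distributed on $\Lambda\cap B_h$ and $\Lambda'\cap B_s$. By Jensen's inequality and periodicity,
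$$
\|M_\Lambda^hM_{\Lambda'}^sf\|_r^2\le\sup_x\mathbb P\big(|x-z-z'|\le r\big)\,\|f\|_{3h}^2 .
$$
Let $\ell\ge k$ be the rank of $\Lambda$. The event above forces $z'$ to lie within distance $r$ of $x+\operatorname{span}\Lambda$. Since $\Lambda'$ has full rank, this has probability at most $C\min(1,r/s)^{d-\ell}$. Given $z'$, the event has probability at most $C(r/h)^\ell$. The product of these two bounds is $C(r/h)^d\min(h/r,\sqrt\gamma)^{d-\ell}$, and \eqref{u2} follows.

Now let $h_i=2^ir$ for $0\le i\le m$, where $m$ is the largest integer with $h_m\le R/C_1$. The operators $T_{h_i}$ commute, so
$$
u=T_{h_0}u+\sum_{i=0}^{m-1}\Big\{(1-T_{h_i})T_{h_{i+1}}u-(1-T_{h_{i+1}})T_{h_i}u\Big\}+(1-T_{h_m})u .
$$
We apply \eqref{u2}, and then \eqref{u1} with $t=R/C$. This gives
$$
\|u\|_r\le C\Theta\sum_{i=0}^m(r/h_i)^{d/2}(h_i/R)^d\,\|u\|_R\le C\Theta\,(r/R)^{d/2}\|u\|_R ,
$$
which is \eqref{u0}.
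\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor}]
The inequalities \eqref{n1}--\eqref{n3} are stable under passing to a comparable matrix, so we may build the network from $aI$. Poincar\'e's inequalities on $F$ and on $Y$ show that the partition $\{F,Y\setminus F\}$ satisfies \eqref{part}, with $Y$ in place of $Q_N$ and $C=C(d)$. We use this partition in the proof of Theorem \ref{net}. Every symmetry $g$ of $Y$ then acts on each $\Gamma_j$ by $(i,z)\mapsto(i,gz)$, and it fixes the vertices $(i,0)$. If $G$ is a cluster containing $(i,0)$, then $V_G$ is invariant under all such $g$, and hence equals $\{0\}$ or $\R^d$. Thus $k=d$ in Theorem \ref{up}.
\end{proof}

\section{Lower bounds}\label{s5}

\begin{thm}\label{low}
Assume (S) or (P). If $\Gamma_j$ has a cluster $G$ of rank $\ell$ with $0<\ell<d$, then
$$
\Lip(R)\ge c\min\Big(R,\sqrt{\sigma_j/\sigma_{j+1}}\Big)^{d-\ell}.
$$
\end{thm}

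\begin{proof}
Since $\Lip(R)$ is nondecreasing and at least $1$, we may assume that $R$ is large and $R^2\le\sigma_j/\sigma_{j+1}$. We construct a solution that stretches $G$ and leaves the other clusters at rest.

Let $l\le j$ be the first level at which $G$ contains an infinite cluster $G'$. Let $b$ be a basis vector of $\Lambda_{G'}\subset\Lambda_G$. By translation we may assume that $G'$ contains a vertex $\alpha_0$ with $x_{\alpha_0}=0$. Put $e=1$ in the scalar case and $e=b$ for elasticity. Let $\psi_\alpha$ be the constant $(b\cdot\theta_\alpha)e$ for $\alpha\in G$, and let $\psi_\alpha=0$ otherwise.

An edge of $\Gamma_i$ with $i\le j$ has both endpoints in $G$ or none. If $i<l$, it contributes nothing to $\cE_i(\psi;\cdot)$, because $\theta$ is constant on finite clusters. Hence
\begin{equation}\label{l1}
\cE(\psi;Q(z,C))\le C(\sigma_l+\sigma_{j+1}R^2)\le C\sigma_l\qquad\text{for }z\in Q_{3R},
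\end{equation}
and the left side vanishes unless $\dist(z,V_G)\le C$. Let $u$ solve $\cL(u)=0$ in $Q_R$, with $u=H\psi$ outside $Q_R$. By energy minimality and \eqref{n2},
\begin{equation}\label{l2}
E(u;Q_{2R})\le E(H\psi;Q_{2R})\le C\sigma_lR^\ell .
\end{equation}

For $y\in\Lambda_G$ let $f(y)=e\cdot(Ju)_{\alpha_0+y}(y)$. The vertices $\alpha_0+y$ and $\alpha_0+y+b$ are joined in $\Gamma_l$ by a path of bounded length. Since $b\cdot Wb=0$ for skew-symmetric $W$, \eqref{n1} gives
\begin{equation}\label{l3}
\sigma_l|\Delta_bf(y)|^2\le CE(u;Q(y,C)).
\end{equation}
If $y\in Q_{2R}$ and $\dist(y,Q_R)\ge C$, then $Ju=JH\psi$ at $\alpha_0+y$. For such $y$, \eqref{n3} and \eqref{l1} give
\begin{equation}\label{l4}
\big|f(y)-|e|^2\,b\cdot y\big|\le C .
\end{equation}

At least $cR^{\ell-1}$ distinct lines $y+\Z b\subset\Lambda_G$ meet $Q_{R/2}$. Intersect them with $Q_{R+C_1}$, where $C_1$ is so large that \eqref{l4} applies at both ends. By \eqref{l2} and \eqref{l3}, one of the resulting sets $S$ satisfies
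$$
\sum_{y\in S}|\Delta_bf(y)|^2\le CR,\qquad\text{while}\qquad\sum_{y\in S}\Delta_bf(y)\ge cR
$$
by \eqref{l4}. Let $0<\varepsilon<1/4$. As the line meets $Q_{R/2}$, at most $C(\varepsilon R+1)$ points of $S$ lie outside $Q_{(1-\varepsilon)R}$. Their contribution to the second sum is at most $C(\varepsilon+1/R)^{1/2}R$. We fix a small structural $\varepsilon$. For large $R$ there is then a point $y\in Q_{(1-\varepsilon)R}$ with $\Delta_bf(y)\ge c$. By \eqref{l3}, $E(u;Q(y,C))\ge c\sigma_l$. On the other hand $Q(y,\varepsilon R)\subset Q_R$, and the energy on this cube is bounded by \eqref{l2}. Therefore $\Lip(R)\ge cR^{d-\ell}$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main2}]
By the last assertion of Theorem \ref{net}, the numbers $k$ and $\gamma$ of the network are those of the medium. So \eqref{upper} and \eqref{lower} follow from Theorems \ref{up} and \ref{low}.
\end{proof}

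\begin{proof}[\bf Proof of Theorem \ref{main3}]
Since $k\ge1$, Theorem \ref{up} gives $\Lip(R)\le C\min(R,\sqrt\gamma)^{d-1}$. Let $c$ be the constant in Theorem \ref{low}. If $\Lip(R_0)<cR_0$, then $\sigma_j/\sigma_{j+1}<R_0^2$ at each degenerate level. Hence $\gamma\le R_0^{2n}$, where $n$ is bounded by a structural constant.
\end{proof}

\section{$L^p$ estimates for $\cL(u)=\operatorname{div}F$}\label{s6}

Let $\Pi$ be the orthogonal projection in $L^2(\R^d)$ onto the closure of $\{A^{1/2}Dv:v\in C_0^\infty\}$. By Korn's inequality on balls and annuli, this closure consists of all $A^{1/2}Du$ with $u\in H^1_{\rm loc}$ and $Du\in L^2$. The projection commutes with integer translations, and $\Pi g=A^{1/2}Du$ means that $\cL(u)=-\operatorname{div}(A^{1/2}g)$. Put
$$
[f](z)=\|f\|_{L^2(z+Y)},\qquad \|f\|_p=\|[f]\|_{\ell^p(\Z^d)} .
$$
Theorem \ref{main1} states that $\|\Pi f\|_p\le C_p\|f\|_p$ for $f\in L^2$.

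Fix smooth, real, even functions $\omega_m$, $m\ge0$, on $\R/2\pi\Z$, which we identify with $[-\pi,\pi]$. We require that $\omega_m$ be supported in $\{\pi/4\le2^m|s|\le\pi\}$, that $|\omega_m^{(i)}|\le C_i2^{im}$, and that $\sum_m\omega_m(s)^2=1$ for $s\ne0$. We use the classical Littlewood--Paley inequality on $\Z$: for any Hilbert space $X$ and $1<p<\infty$,
\begin{equation}\label{LP1}
\Big\|\Big(\sum_m\|\widehat\omega_m*f\|_X^2\Big)^{1/2}\Big\|_{\ell^p(\Z)}\le C_p\|f\|_{\ell^p(\Z;X)} .
\end{equation}
As on $\R$, this is an instance of the Hilbert space valued Calder\'on--Zygmund theorem \cite{Stein}.

Let $b_1,\dots,b_L$ be the list obtained by concatenating the bases of all $\Lambda\in\cF$, keeping repetitions. We identify $L^2(\R^d)$ with $\ell^2(\Z^d;L^2(Y))$, so that $\tau_z$ has the symbol $e^{iz\cdot\xi}$. For $\mathbf m=(m_1,\dots,m_L)$ let $\Psi_{\mathbf m}$ have the symbol $\prod_j\omega_{m_j}(b_j\cdot\xi)$. These operators are self-adjoint and commute with $\Pi$, and $\sum\Psi_{\mathbf m}^2=1$ on $L^2$. For $f\in L^2$,
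\begin{equation}\label{LP}
C_p^{-1}\|f\|_p\le\Big\|\Big(\sum_{\mathbf m}[\Psi_{\mathbf m}f]^2\Big)^{1/2}\Big\|_{\ell^p}\le C_p\|f\|_p .
\end{equation}
The second inequality follows by applying \eqref{LP1} successively on the lines $z+\Z b_j$, $j=1,\dots,L$. The first follows from the second by duality.

\begin{lemma}\label{weight}
There is an operator $\mathcal N$ on nonnegative functions on $\Z^d$, bounded on $\ell^q$ for $1<q<\infty$ with a structural bound depending on $q$, such that
\begin{equation}\label{w0}
\sum_z[\Pi\Psi_{\mathbf m}f]^2\,w\le C\sum_z[\Psi_{\mathbf m}f]^2\,\mathcal Nw
\end{equation}
for all $\mathbf m$, all $f\in L^2$ and all $w\ge0$.
\end{lemma}

\begin{proof}
Let $h_j=2^{m_j}$ and $z_j=h_jb_j$, and define
$$
T=\prod_{j=1}^L\Delta_{z_j}^2,\qquad M=\prod_{j=1}^L\Big(\frac1{h_j}\sum_{0\le i<h_j}\tau_{ib_j}\Big).
$$
Choose $d$ of the vectors $z_j$ whose determinant has the largest absolute value. Let $K_0$ be the sum of the corresponding segments $[-z_j,z_j]$. By Cramer's rule $K_0$ contains every $\pm z_j$. For $\Lambda\in\cF$, let $j(\Lambda)$ minimize $h_j$ among the indices that belong to the basis of $\Lambda$. Then $K_0$ contains the ball of radius $ch_{j(\Lambda)}$ in $\operatorname{span}\Lambda$. Put $K=C_1K_0$ with $C_1$ large. Then $B_1\subset K$, and the factor $\prod_\Lambda\Delta^2_{z_{j(\Lambda)}}$ of $T$ is adapted to $K$. The other factors are differences by vectors in $K$. Applying Theorem \ref{Cacc} $d+2$ times, we obtain
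\begin{equation}\label{w1}
E(T^{d+2}u;\rho K)\le C\rho^{-d-2}E(u;C_2\rho K)
\end{equation}
for $\rho\ge1$ and any solution $u$ in $C_2\rho K$.

The operator $M$ is an average of translations $\tau_y$ with $y+Y\subset K$, provided $C_1$ is large. Since the $d$ chosen vectors are linearly independent, each coefficient of $M$ is at most the product of the corresponding $h_j^{-1}$. This product is at most $C/|K|$. By Jensen's inequality,
\begin{equation}\label{w2}
[Mg](0)\le C|K|^{-1/2}\|g\|_{L^2(K)} .
\end{equation}

Let $K_l=2^lC_2K$ for $l\ge1$. Decompose $g\in L^2$ as $\sum_{l\ge0}g_l$, where $g_0=g\chi_{K_1}$ and $g_l=g\chi_{K_{l+1}\setminus K_l}$ for $l\ge1$. For $l\ge1$ we have $\Pi g_l=A^{1/2}Du_l$ with $\cL(u_l)=0$ in $K_l$. Thus \eqref{w1} gives
$$
\|T^{d+2}\Pi g_l\|_{L^2(K)}\le C2^{-l(d+2)/2}\|g_l\|_{L^2},
$$
and this is trivially true for $l=0$. We combine it with \eqref{w2}, the Cauchy inequality and translation invariance to find
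$$
[MT^{d+2}\Pi g](z)^2\le C\sum_{l\ge2}\frac{2^{-l}}{|K_l|}\sum_{y\in\Z^d\cap K_l}[g](z+y)^2 .
$$
It follows that
\begin{equation}\label{w3}
\sum_z[MT^{d+2}\Pi g]^2\,w\le C\sum_z[g]^2\,\cM w,\qquad \cM w(z)=\sup_S\frac1{|S|}\sum_{y\in\Z^d\cap S}w(z+y).
\end{equation}
The supremum is over the parallelepipeds $S=\sum[-r_jb_j,r_jb_j]$, $r_j\ge1$, spanned by $d$ linearly independent vectors of our list. Let $\cM_j$ be the one-dimensional Hardy--Littlewood maximal operator along $b_j$. Any $d$ independent vectors $b_j$ generate a subgroup of finite index in $\Z^d$. Hence $\cM$ is dominated by a finite sum of translates of compositions of the $\cM_j$, and it is bounded on $\ell^q$.

It remains to invert $MT^{d+2}$ on the range of $\Psi_{\mathbf m}$. Its symbol is $\prod_j\lambda_{h_j}(b_j\cdot\xi)$, where
$$
\lambda_h(s)=\frac{(e^{ihs}-1)^{2d+5}}{h(e^{is}-1)} .
$$
For $h=2^m$, let $\widetilde\omega_m$ equal $1$ on the support of $\omega_m$, be supported in $\{\pi/8\le h|s|\le3\pi/2\}$, and satisfy the same derivative bounds as $\omega_m$. On its support $|e^{ihs}-1|\ge c$. So the $i$th derivative of $\widetilde\omega_m/\lambda_h$ is bounded by $C_ih^i$, and its $l$th Fourier coefficient is bounded by $Ch^{-1}(1+|l|/h)^{-2}$. Let $\Phi$ have the symbol $\prod_j(\widetilde\omega_{m_j}/\lambda_{h_j})(b_j\cdot\xi)$. Applying the Cauchy inequality to each factor, we get
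\begin{equation}\label{w4}
\sum_z[\Phi g]^2\,w\le C\sum_z[g]^2\,\cM_L\cdots\cM_1w .
\end{equation}
Since $\Pi\Psi_{\mathbf m}=\Phi MT^{d+2}\Pi\Psi_{\mathbf m}$, the estimate \eqref{w0} follows from \eqref{w3} and \eqref{w4}, with $\mathcal N=\cM\cM_L\cdots\cM_1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main1}]
The case $p=2$ is clear. As $\Pi$ is self-adjoint, it is enough to treat $p>2$, for which we use a duality argument familiar from \cite{CF}. Let $q\in(1,\infty)$ be the exponent conjugate to $p/2$, and let $w\ge0$ satisfy $\|w\|_{\ell^q}=1$. By Lemma \ref{weight}, H\"older's inequality and the upper bound in \eqref{LP},
$$
\sum_z\sum_{\mathbf m}[\Psi_{\mathbf m}\Pi f]^2\,w\le C\sum_z\sum_{\mathbf m}[\Psi_{\mathbf m}f]^2\,\mathcal Nw\le C_p\|f\|_p^2 .
$$
Taking the supremum over $w$ and using the lower bound in \eqref{LP}, we obtain $\|\Pi f\|_p\le C_p\|f\|_p$. With $f=-A^{-1/2}F$, this is \eqref{CZ}.
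\end{proof}

\begin{remark}\label{re-N}
For $p\ne2$, no constant depending only on $d$ and $p$ makes \eqref{CZ} true for all periodic scalar $A$. By duality we may take $p>2$. Let $\Pi_0$ be the projection for the Laplacian. Choose disjoint closed balls $B,B'\subset Y$ and a bounded field $f$ supported in $B$ with $\Pi_0f\not\equiv0$ on $B'$. Let $f_m$ be the restriction of $f$ to $m$ disjoint closed congruent cubes in $B$, chosen so that $f_m\to f$ in $L^2$ along a sequence $m\to\infty$. Shrink these cubes and move them around the torus, one at a time, avoiding $B'$. This produces a diffeomorphism of $\R^d$ that commutes with integer translations, is the identity on $B'$, and sends the cubes into $m$ different cells. It transforms the Laplacian into a periodic operator of the form \eqref{op} and preserves local energies. A universal constant in \eqref{CZ} would therefore give $\|\Pi_0f_m\|_{L^2(B')}\le Cm^{1/p-1/2}\to0$, a contradiction.
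\end{remark}

\end{document}
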